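\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\bA{\mathbb A}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cU{\mathcal U}
\newcommand\al{\alpha}
\newcommand\lam{\lambda}
\newcommand\gam{\gamma}
\newcommand\IC{\operatorname{IC}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ini{\operatorname{in}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Positivity of the Satake isomorphism for Kac--Moody groups}
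\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split symmetrizable Kac--Moody group over a non-archimedean local field whose residue field has $q$ elements. We prove that the inverse Satake transform of an irreducible character of the dual group, suitably normalized, is a combination of double cosets with coefficients in $\ZZ_{\ge0}[q]$. These coefficients are $q$-analogs of weight multiplicities. We identify them with Poincar\'e polynomials of hyperbolic stalks of intersection complexes on explicit finite-dimensional varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The theorem of Lusztig and Kato}
Let $\mathcal K$ be a non-archimedean local field, $\mathcal O$ its ring of integers and $q$ the size of the residue field. For a split reductive group $G$, the Satake isomorphism $S$ identifies the spherical Hecke algebra with the representation ring of the dual group $G^\vee$. Each side has a preferred basis indexed by dominant coweights: the characteristic functions $\delta_\mu$ of double cosets, and the characters $\chi_\lam$ of the irreducible representations $L(\lam)$. Lusztig \cite{Lu} and Kato \cite{Kat} showed that
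\begin{equation}\label{E:LK}
S^{-1}\bigl(q^{\langle\lam,\rho^\vee\rangle}\chi_\lam\bigr)=\sum_{\mu\le\lam}q^{\langle\lam-\mu,\rho^\vee\rangle}\,c_{\lam\mu}(q^{-1})\,\delta_\mu ,
\end{equation}
where $c_{\lam\mu}(t)$ is a polynomial with \emph{non-negative} integer coefficients and $c_{\lam\mu}(1)=\dim L(\lam)_\mu$. Its coefficients are the dimensions of stalks of an intersection complex on the affine Grassmannian.

\subsection{Kac--Moody groups}
Braverman and Kazhdan \cite{BK} constructed the spherical Hecke algebra and the Satake isomorphism for untwisted affine groups. They expected that their theorem extends to all symmetrizable Kac--Moody groups, and that the isomorphism has a description of Lusztig's type. The extension was found by Gaussent and Rousseau \cite{GR}. The element $S(\delta_\mu)$ was then computed by Braverman, Kazhdan and Patnaik \cite{BKP} in the untwisted affine case, and by Bardy-Panse, Gaussent and Rousseau \cite{BGR} in general. The answer is Macdonald's formula multiplied by a correction factor $\mathfrak m$, which is an explicit product in affine type and is far more complicated otherwise \cite{MPW}. Inverting it gives \eqref{E:LK} with $c_{\lam\mu}$ expressed as a sum with signs.

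\subsection{The result}
We prove that the positivity theorem of Lusztig and Kato holds for every symmetrizable Kac--Moody group and all dominant $\lam$ and $\mu$ (Theorem \ref{T:main}). There is no restriction on the type, the level or the stabilizer of $\lam$. We also give the coefficients of $c_{\lam\mu}$ a cohomological meaning. As far as we know, the statement is new already for the affine groups of \cite{BK}.

The closest earlier positivity theorem is due to Slofstra \cite{Sl}. It concerns the direct generalization of Lusztig's $q$-analog studied in \cite{Vi,BF}, and covers affine algebras at positive level together with some indefinite cases. In infinite type those polynomials are not the coefficients in \eqref{E:LK}, and they can have negative coefficients; see \ref{SS:example}. Bouthier and Vasserot \cite{BV} have established a geometric Satake equivalence of abelian categories for affine groups. Their main theorems do not address the purity of stalks, and we do not use them. For the difficulties with a Kazhdan--Lusztig involution in this setting see \cite{DLM}.

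\subsection{The method}
We replace the affine Grassmannian by affine varieties $\cM^\lam_\mu$ of finite dimension. Each real coweight $\xi$ defines a hyperbolic stalk of their intersection complex, and this stalk is pure by Braden's theorem. We compute how it changes as $\xi$ moves in the Tits cone. The main point is that only real roots give walls there. It follows that the stalk computes $\dim L(\lam)_\mu$ when $\xi$ is very dominant, and $c_{\lam\mu}$ when $\xi$ is dominant and small.

Several ingredients are adapted from other work. The varieties are modelled on the Coulomb branches of \cite{BFN2,NW}, with the coordinates and symplectic form of \cite{FKMM}. The filtration and the monopole functions of Section \ref{S:var} follow \cite{BFN1,MW}. That Coulomb branches have symplectic singularities was shown in \cite{We,Bel}, and our use of dimension estimates goes back to \cite{MV}. Section \ref{S:vertex} is related to the Hamiltonian reduction of \cite{KPW}. The idea of reaching $q$-analogs from weight multiplicities by varying a hyperbolic localization is due, in finite type, to Patimo \cite{Pa}. We prove directly all the properties of $\cM^\lam_\mu$ that we need.

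\subsection{Further questions}
The polynomials $c_{\lam\mu}$ also make sense for a non-symmetrizable Cartan matrix, if $\chi_\lam$ is defined by the Weyl--Kac formula. We have not been able to prove positivity there: the symmetrizer enters both the symplectic form and the monopole functions.

Theorem \ref{T:main}(3) is, for our varieties, the numerical part of the geometric Satake conjecture of \cite{BFN2}. We neither use nor prove an identification with Coulomb branches. We also do not compute the ordinary stalks, which are the subject of the conjectures of \cite{BF}.

\subsection{Organization of the paper}
Section \ref{S:gen} collects facts about attracting sets, and Section \ref{S:main} states the theorem. The varieties are constructed in Section \ref{S:var}, and the dimension estimates are proved in Section \ref{S:dim}. Section \ref{S:vertex} compares $\cM^\lam_\mu$ with $\cM^\lam_{\mu+k\al_i}$. The proof is completed in Section \ref{S:wall}.

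\section{Generalities on attracting sets}\label{S:gen}

\subsection{Gradings}
All schemes are of finite type over $\CC$. Let $Y$ be an affine scheme whose ring of functions is $\RR$-graded. We write $Y^{\le0}$ for the zero set of the homogeneous functions of positive degree. A point $o$ is \emph{fixed} if all homogeneous functions of non-zero degree vanish at $o$. In that case $Y_o$ denotes the subscheme cut out by the homogeneous functions of degree $\ge0$ that vanish at $o$.

\begin{Lem}\label{L:att}
\begin{enumerate}
\item Suppose that $\CC[Y]$ is finite over the subalgebra generated by homogeneous elements $f_1,\dots,f_m$. Then $Y^{\le0}$ is the zero set of those $f_j$ that have positive degree.
\item Let $\phi:Y\to Y'$ be a graded morphism, smooth at a fixed point $o$. Then $Y_o\simeq Y'_{\phi(o)}\times\bA^\kappa$ over $Y'_{\phi(o)}$, where $\kappa$ is the dimension of the part of negative degree in the relative cotangent space at $o$.
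\end{enumerate}
\end{Lem}
\begin{proof}
(1) A homogeneous function of positive degree satisfies a monic equation whose other coefficients are polynomials in the $f_j$, homogeneous of positive degree. Each of their monomials contains an $f_j$ of positive degree.

(2) Homogeneous lifts of a basis of the relative cotangent space give a graded map $Y\to Y'\times\bA^m$ that is \'etale at $o$. The ring $\CC[Y_o]$ is generated in negative degrees. It is therefore determined, degree by degree, by the infinitesimal neighbourhoods of $o$ in $Y$, and these are preserved by \'etale maps.
\end{proof}

\subsection{Weights}\label{SS:weights}
Let $Y$ be an irreducible variety of dimension $2n$. We regard its intersection complex $\IC$ as a Hodge module \cite{Sa}, equal to $\QQ[2n](n)$ on the smooth locus. It is self-dual and pure of weight $0$. For a locally closed $Z\subset Y$ put
$$
h(Z)=\sum_{k,m}(-1)^{k+m}\dim\gr^W_mH^k_c(Z,\IC)\;t^{-m/2}.
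$$
This is additive in $Z$. A direct factor $\bA^1$ contributes $t^{-1}$, and a direct factor $\CC^*$ contributes $t^{-1}-1$. At $t^{1/2}=-1$ we get the Euler characteristic. If $Z$ is stable under a torus acting on $Y$, this value depends only on the fixed locus of $Z$.

Suppose that $Y$ is normal and affine, and that $\CC^*$ acts on it with finitely many fixed points. Let $Y^+$ and $Y^-$ be the sets of points having a limit in the one and in the other direction. Braden's theorem \cite[Theorem 1]{Br} and duality give
\begin{equation}\label{E:braden}
H^k_c(Y^+,\IC)\simeq H^{-k}_c(Y^-,\IC)^*.
\end{equation}
The isomorphism is built from adjunction maps, so it respects Hodge structures. The left side has weights $\le k$ and the right side has weights $\ge k$. Hence both are pure, and
\begin{equation}\label{E:pure}
h(Y^+)=\sum_k\dim H^k_c(Y^+,\IC)\,t^{-k/2}.
\end{equation}

\subsection{Symplectic varieties}\label{SS:sympl}
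We call a normal variety \emph{symplectic} if it has canonical singularities and a symplectic form on its smooth locus. By \cite{Na} this agrees with the usual definition. We use two theorems.

By Kaledin \cite[Theorems 2.3 and 2.5]{Kal}, a symplectic variety is a finite union of symplectic leaves, and the normalization of the closure of each leaf is again symplectic. By Kebekus \cite[Theorem 5.2]{Ke}, forms defined on the smooth locus can be pulled back along arbitrary morphisms between varieties with klt (in particular canonical) singularities. This pull-back is functorial and extends the usual one.

\begin{Lem}\label{L:semismall}
Let $Y$ be an affine symplectic variety of dimension $2n$. Let $\CC^*$ act on $Y$, preserving the form, with finitely many fixed points. If $Z$ is closed in $Y^+$ or in $Y^-$, then $H^k_c(Z,\IC)=0$ for $k>0$, and $\dim H^0_c(Z,\IC)$ is the number of irreducible components of $Z$ of dimension $n$.
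\end{Lem}
\begin{proof}
Let $L$ be a leaf with form $\omega_L$, let $\hat L$ be the normalization of its closure, and let $Z'\subset L\cap Y^\pm$ be smooth and connected. After inverting the action if necessary, the action map $\CC^*\times Z'\to L$ extends to $\bA^1\times Z'\to\hat L$, and it contracts $0\times Z'$ to a point. The pull-back of $\omega_L$ restricts to $\omega_L|_{Z'}$ on $\tau\times Z'$ for every $\tau\ne0$, and to zero for $\tau=0$. Thus $Z'$ is isotropic, and $2\dim(L\cap Y^\pm)\le\dim L$.

Local Hamiltonian flows are transitive on $L$, so the cohomology sheaves of $\IC$ are locally constant on $L$. If $L$ is not open, they lie in degrees $<-\dim L$. Hence $H^k_c(Z\cap Y^{\rm sing},\IC)=0$ for $k\ge0$. The open leaf contributes in degrees $\le0$. Its contribution in degree $0$ has weight $0$ and has a basis indexed by the $n$-dimensional components of $Z$. The connecting map into it vanishes, because its source has weights $\le-1$.
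\end{proof}

\section{The main result}\label{S:main}

\subsection{Notation}
Let $G$ be a split minimal Kac--Moody group with coweight lattice $\Lambda$ and Weyl group $W$. Let $\al_i\in\Lambda$ ($i\in I$) be the simple roots of $G^\vee$ and $\al_i^\vee$ its simple coroots. Both families are assumed linearly independent. From now on a \emph{root} is a root of $G^\vee$. We fix a linear form $\rho^\vee$ with $\langle\al_i,\rho^\vee\rangle=1$ for all $i$.

For $i\ne j$ put $m_{ij}=-\langle\al_j,\al_i^\vee\rangle$, and write $i\sim j$ if $m_{ij}>0$. We assume that there are positive integers $d_i$ with $d_im_{ij}=d_jm_{ji}$. We also fix a total order on $I$.

Let $Q$ be the root lattice and $Q_+$ its positive cone, so that $\mu\le\lam$ means $\lam-\mu\in Q_+$. For Latin letters a subscript denotes a coordinate: $a=\sum a_i\al_i\in Q$, and $\hgt a=\sum a_i$. For $\lam,\mu,\xi,\zeta\in\Lambda_\RR$ it denotes a pairing: $\xi_i=\langle\xi,\al_i^\vee\rangle$. The pairing $(\xi,a)=\sum d_ia_i\xi_i$ on $\Lambda_\RR\times Q$ is $W$-invariant, and it is symmetric and even on $Q$. The Tits cone is the union of the $W$-translates of the closed dominant chamber; it is convex. We write $[f]_\mu$ for the coefficient of $e^\mu$ in a series $f$.

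\subsection{The Satake isomorphism}\label{SS:satake}
The spherical Hecke algebra consists of the sums $\sum a_\mu\delta_\mu$ over dominant $\mu\in\Lambda$ whose support lies in finitely many sets $\lam-Q_+$. The map $S$ identifies it with the algebra of $W$-invariant series $\sum a_\mu e^\mu$ with the same support condition \cite{BK,GR}. We normalize $\delta_\mu$ and $S$ as in \cite{BGR}. With products over positive real roots $\beta$, set
$$
\Delta=\prod_\beta\frac{1-te^{-\beta}}{1-e^{-\beta}},\qquad
{}^w\!\Delta=\Delta\prod_{w^{-1}\beta<0}\frac{t-e^{-\beta}}{1-te^{-\beta}},
$$
$$
\mathfrak m=\frac{W(t)}{\sum_w{}^w\!\Delta},\qquad
P_\mu=\frac{\mathfrak m}{W_\mu(t)}\sum_{w\in W}{}^w\!\Delta\,e^{w\mu}.
$$
Here $W(t)$ and $W_\mu(t)$ are the Poincar\'e series of $W$ and of the stabilizer of $\mu$. The series $\mathfrak m$ and $P_\mu$ are $W$-invariant, have coefficients in $\ZZ[t]$, and have highest terms $1$ and $e^\mu$ \cite{BGR,MPW}. Macdonald's formula \cite[Theorem 7.3]{BGR} states that
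\begin{equation}\label{E:mac}
S(\delta_\mu)=q^{\langle\mu,\rho^\vee\rangle}P_\mu|_{t=q^{-1}}.
\end{equation}
We have $P_0=1$, and $P_\mu|_{t=0}=\chi_\mu$ by the Weyl--Kac formula. Put
$$
\Theta=(\mathfrak m\Delta)^{-1},\qquad c_{\lam\mu}(t)=[\chi_\lam\Theta]_\mu\in\ZZ[t].
$$

For dominant $\lam$ and any $\mu\le\lam$ we define in Section \ref{S:var} an affine variety $\cM^\lam_\mu$ of dimension $2\hgt(\lam-\mu)$, with closed subsets $\cM^{\lam,+}_\mu$ and $\mathcal C^\lam_\mu$.

\begin{Thm}\label{T:main}
Let $G$ be symmetrizable, let $\lam$ be dominant, let $\mu\le\lam$, and put $n=\hgt(\lam-\mu)$.
\begin{enumerate}
\item Formula \eqref{E:LK} holds, the sum being over dominant $\mu$. For these $\mu$ the polynomial $c_{\lam\mu}$ has non-negative integer coefficients and degree at most $n$, and $c_{\lam\mu}(1)=\dim L(\lam)_\mu$.
\item For dominant $\mu$, the space $H^*_c(\mathcal C^\lam_\mu,\IC)$ vanishes in odd degrees, and
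$$
c_{\lam\mu}(t)=\sum_j\dim H^{-2j}_c(\mathcal C^\lam_\mu,\IC)\,t^j .
$$
\item For every $\mu$, the space $H^*_c(\cM^{\lam,+}_\mu,\IC)$ is concentrated in degree $0$ and has dimension $\dim L(\lam)_\mu$. This is also the number of $n$-dimensional irreducible components of $\cM^{\lam,+}_\mu$.
\end{enumerate}
\end{Thm}

In particular $S^{-1}(\chi_\lam)$ is a non-negative function, and its support consists exactly of the double cosets of the dominant weights of $L(\lam)$.

Formula \eqref{E:LK} itself is a formal consequence of \eqref{E:mac} and part (1) of the next lemma (cf.\ \cite{Vi,MPW}).

\begin{Lem}\label{L:theta}
Let $f$ be a $W$-invariant series supported in $\lam-Q_+$.
\begin{enumerate}
\item We have $f=\sum[f\Theta]_\mu P_\mu$, the sum being over dominant $\mu$. In particular $[\Theta]_\mu=0$ for dominant $\mu\ne0$.
\item If $\mu_i=-1$, then $[f\Theta]_\mu=t\,[f\Theta]_{\mu+\al_i}$.
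\end{enumerate}
\end{Lem}
\begin{proof}
(1) By triangularity $f$ is a possibly infinite combination of the $P_\nu$. So it suffices to show, for dominant $\mu$ and $\nu$, that $[P_\nu\Theta]_\mu$ is $1$ if $\mu=\nu$ and $0$ otherwise. If $e^\mu$ occurs in $e^{w\nu}\,{}^w\!\Delta/\Delta$, then $\mu=w\nu-a$ with $a\in Q_+\cap(-wQ_+)$. Therefore
$$
\nu\le\nu-w^{-1}a=w^{-1}\mu\le\mu\le w\nu\le\nu .
$$
Thus $a=0$ and $\mu=\nu=w\nu$. Such terms add up to $W_\nu(t)$.

(2) We have $(1-te^{-\al_i})f\Theta=(1-e^{-\al_i})F$ with $F$ invariant under $s_i$, and $s_i\mu=\mu+\al_i$.
\end{proof}

The remaining assertions of the theorem depend only on the Cartan matrix, the integers $\lam_i$ and the element $\lam-\mu$. \emph{We therefore assume from now on that the map $\Lambda\to\ZZ^I$, $\lam\mapsto(\lam_i)$, is surjective.}

\subsection{An example}\label{SS:example}
Take type $A_1^{(1)}$ with $\delta=\al_0+\al_1$, and let $\lam_0=1$, $\lam_1=0$. The series $\Theta$ has coefficient $t-1$ at each $-\al_i$ and coefficient $0$ at $-\delta$. Hence $c_{\lam,\lam-\delta}=1+(t-1)=t$, and $c_{0,-\delta}=0$. The polynomials of \cite{Vi,Sl} for these two pairs are $t^2$ and $t^2-t$. The coefficient in \eqref{E:LK} for the first pair is $q$. Unlike a Kazhdan--Lusztig polynomial, it has no constant term, so it cannot come from an ordinary stalk of an intersection complex.

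\section{The varieties $\cM^\lam_\mu$}\label{S:var}

\subsection{Definition}
Fix a dominant $\lam$ and $\mu=\lam-v$ with $v\in Q_+$, and put $n=\hgt v$. Let $\bA^v$ be the space of tuples of monic polynomials $A_i(z)$ of degrees $v_i$. Put
$$
p_i=z^{\lam_i}\prod_{j\ne i}A_j^{m_{ij}},\qquad\deg p_i=2v_i+\mu_i .
$$
Consider the affine scheme of tuples $(A_i,B_i^+,B_i^-)_{i\in I}$ with $\deg B_i^\pm<v_i$ and
\begin{equation}\label{E:eq}
B_i^+B_i^-\equiv-p_i\pmod{A_i}.
\end{equation}
Let $\cU$ be the subset where the following \emph{sign condition} holds at every $x\in\CC$.
\begin{quote}
The indices $i$ with $A_i(x)=0$ can be given signs $\epsilon_i$ such that $B_i^{\epsilon_i}(x)\ne0$, and $\epsilon_i\ne\epsilon_j$ whenever $i\sim j$.
\end{quote}
Signs chosen at $x$ serve for all roots near $x$ of all nearby tuples, so $\cU$ is open. Near $x$ the unit $B_i^{\epsilon_i}$ is arbitrary and determines $B_i^{-\epsilon_i}$. Hence $\cU\to\bA^v$ is smooth of relative dimension $n$. Its general fiber is a torus, so $\cU$ is irreducible. Define
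$$
\cA=\Gamma(\cU,\mathcal O_\cU),\qquad\cM=\cM_\mu=\cM^\lam_\mu=\operatorname{Spec}\cA .
$$
If $\mu\not\le\lam$ we set $\cM_\mu=\emptyset$.

\subsection{Coordinates}\label{SS:coord}
Let $R=\bigsqcup R_i$ with $|R_i|=v_i$. Labelling the roots of $A_i$ as $x_r$ ($r\in R_i$) gives a smooth ramified cover $\tilde\cU\to\cU$ with group $\mathfrak S=\prod\mathfrak S_{v_i}$. Put $y_r^\pm=B_i^\pm(x_r)$ and $y_r=y_r^+$. Away from the hyperplanes listed below, $\tilde\cU$ is the product of an open subset of $\bA^R$ and a torus with coordinates $y_r$. Over a general point of one of these hyperplanes it looks as follows.

(a) Over $x_r=0$, $r\in R_i$, there are two charts. In one of them $y_r$ is an invertible coordinate, and in the other $y_r/x_r^{\lam_i}$ is.

(b) Over $x_r=x_s$, with $r\in R_i$, $s\in R_j$ and $i\sim j$, there are two charts. Their invertible coordinates are $y_r$, $y_s/(x_r-x_s)^{m_{ji}}$ and $y_r/(x_r-x_s)^{m_{ij}}$, $y_s$ respectively.

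(c) Over $x_r=x_s$, with $r,s\in R_i$, both $y_r$ and $y_s$ are invertible, and $y_r$, $(y_s/y_r-1)/(x_s-x_r)$ are coordinates.

The same description holds with $y^-$ in place of $y^+$.

\subsection{Monopole functions}
Let $\hat I$ be a set with a map $\iota\mapsto\bar\iota$ to $I$ whose fiber over $i$ has $d_i$ elements. For $i<j$ choose a matrix of non-negative integers $m_{\iota\jmath}$ ($\bar\iota=i$, $\bar\jmath=j$) with row sums $m_{ij}$ and column sums $m_{ji}$. This is possible because $d_im_{ij}=d_jm_{ji}$. For $0<a\le v$ put
\begin{equation}\label{E:mon}
M_a^\pm=\sum_{(J_\iota)}\ \prod_{\iota}\frac{\prod_{r\in J_\iota}y_r^\pm}{\prod_{r\in J_\iota,\ s\in R_{\bar\iota}\setminus J_\iota}(x_r-x_s)}\ \prod_{\bar\iota<\bar\jmath}\ \prod_{r\in J_\iota,\ s\in J_\jmath}(x_r-x_s)^{-m_{\iota\jmath}} .
\end{equation}
The sum is over all families of subsets $J_\iota\subset R_{\bar\iota}$ with $|J_\iota|=a_{\bar\iota}$.

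These $\mathfrak S$-invariant functions belong to $\cA$. To see this we check regularity in the charts of \ref{SS:coord}; case (a) is clear. In case (b), suppose that $r$ lies in $k$ of the subsets and $s$ in $l$ of them. The pole of that term has order at most $\min(km_{ij},lm_{ji})$, and its numerator vanishes to order $lm_{ji}$ in one chart and $km_{ij}$ in the other. In case (c), write $y_r^\pm=B_i^\pm(x_r)$ and introduce separate variables for each $\iota$. The sum over one $J_\iota$ is then a divided difference of a regular function of these variables, so it preserves regularity.

Three special cases will be used. The function $M^\pm_{k\al_i}$ is a polynomial in the coefficients of $A_i$ and $B_i^\pm$. The function $M^\pm_{\al_i}$ is the $d_i$-th power of the coefficient of $z^{v_i-1}$ in $B_i^\pm$. Finally, \eqref{E:eq} gives
\begin{equation}\label{E:unit}
M_v^+M_v^-=\pm1\qquad\text{if }\lam=0 .
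\end{equation}

\begin{Prop}\label{P:finite}
\begin{enumerate}
\item The algebra $\cA$ is finite over the subalgebra generated by the coefficients of the $A_i$ and the $M_a^\pm$. In particular $\cM$ is a normal affine variety of dimension $2n$, and $\cU$ is open in it with complement of codimension at least $2$.
\item If $n>0$, the locus in $\cM$ where $A_i=z^{v_i}$ and $B_i^\pm=0$ for all $i$ has dimension less than $n$.
\end{enumerate}
\end{Prop}
\begin{proof}
For $\gam\in\ZZ^R$ put
$$
\|\gam\|=\sum_r|\gam_r|+\sum_i\sum_{r<s\text{ in }R_i}|\gam_r-\gam_s| .
$$
Let $E_\gam$ be the product of $y^\gam$ with the factors
$$
x_r^{\lam_i\max(0,-\gam_r)},\qquad(x_r-x_s)^{-\min(m_{ij}\gam_r,\,m_{ji}\gam_s)},\qquad(x_r-x_s)^{-|\gam_r-\gam_s|},
$$
one for each hyperplane of type (a), (b), (c) respectively. Write $f\in\cA$ as $\sum f_\gam(x)y^\gam$. Filter $\cA$ by the largest $\|\gam\|$ that occurs, and let $\ini f$ be the sum of the terms attaining it.

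We claim that each term $f_\gam y^\gam$ of $\ini f$ lies in $\CC[x]E_\gam$. Along hyperplanes (a) and (b) the required bound holds for every term of $f$, by \ref{SS:coord}. For (c), let $\gam'$ be obtained from $\gam$ by exchanging $\gam_r$ and $\gam_s$, and put $\tau=y_s/y_r$. Consider the sum of those terms of $f$ whose monomial has the form $y^\gam\tau^j$. It is regular in the chart (c), since it is a weight component of $f$ for a torus acting on that chart. By maximality of $\|\gam\|$, its exponents lie between $\gam$ and $\gam'$. So it is a monomial times $\sum_{j\le|\gam_r-\gam_s|}b_j(x)(\tau-1)^j$. Regularity bounds the pole of $b_j$ by $j$, which proves the claim.

Hence $\gr\cA$ is a subalgebra of $\cB=\bigoplus_\gam\CC[x]E_\gam$. Here the product of $E_\gam$ and $E_{\gam'}$ is the usual one if $\|\gam+\gam'\|=\|\gam\|+\|\gam'\|$, and is zero otherwise.

Let $\Sigma$ be the simplicial fan whose cones are given by the possible orderings of $0$ and the numbers $\gam_r/d_i$ ($i\in I$, $r\in R_i$). Its rays are spanned by the vectors $\pm\gam_J$ for non-empty $J\subset R$, where $\gam_J$ has entry $d_i$ on $J\cap R_i$ and $0$ outside $J$. On each cone we have $E_\gam E_{\gam'}=E_{\gam+\gam'}$. So $\cB$ is finite over the subalgebra generated by $\CC[x]$ and the $E_{\pm\gam_J}$.

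The leading terms of \eqref{E:mon} are those in which $J_\iota$ depends only on $\bar\iota$. Thus $\ini M_a^\pm$ is a sum, with signs, of the $E_{\pm\gam_J}$ with $|J\cap R_i|=a_i$. Distinct summands have product zero. So each summand $E$ satisfies
\begin{equation}\label{E:square}
E^2=\pm E\cdot\ini M_a^\pm .
\end{equation}
It follows that $\cB$ is finite over the noetherian subalgebra generated by $\CC[x]^{\mathfrak S}$ and the $\ini M_a^\pm$. The same is then true of $\gr\cA$, and the finiteness in (1) follows. The rest of (1) holds because $\cU$ is smooth and quasi-affine and has the same functions as $\cM$.

For (2), pass to the associated graded ring and then to its finite extension $\cB$. By \eqref{E:square}, it is enough to bound the dimension of the quotient of $\cB$ by all $x_r$ and all $E_{\pm\gam_J}$ with $|J|=1$. A minimal prime of this quotient is $\ZZ^R$-graded. The corresponding component has dimension equal to the rank of the semigroup of those $\gam$ for which $E_\gam$ is not in the prime. If the rank were $n$, this semigroup would meet the interior of a maximal cone of $\Sigma$. It would then contain all the generators $\pm\gam_J$ of that cone. One of them has $|J|=1$, which is a contradiction.
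\end{proof}

\subsection{Gradings}\label{SS:grad}
The torus $\TT=(\CC^*)^I\times\CC^*$ acts on $\cM$. An element $((\tau_i),\tau)$ sends $(A_i,B_i^+,B_i^-)$ to
$$
\bigl(\tau^{v_i}A_i(z/\tau),\ \ \tau_i^{-1}\tau^{v_i}B_i^+(z/\tau),\ \ \tau_i\tau^{v_i+\mu_i}B_i^-(z/\tau)\bigr).
$$
For $\xi\in\Lambda_\RR$ we always write $\zeta=\xi+\mu$. The real cocharacter $((\xi_i),1)$ defines a grading of $\cA$. If $z$ is given degree $1$, then $A_i$, $B_i^+$, $B_i^-$ are homogeneous of degrees $v_i$, $v_i-\xi_i$, $v_i+\zeta_i$. In other words, their coefficients of $z^{v_i-l}$ have degrees $l$, $l-\xi_i$, $l+\zeta_i$. From \eqref{E:mon} we get
\begin{equation}\label{E:deg}
\deg M_a^+=\tfrac12(a,a)-(\xi,a),\qquad\deg M_a^-=\tfrac12(a,a)+(\zeta,a).
\end{equation}
Let $\cM_\mu(\xi)=\cM^{\le0}$ for this grading, and put
$$
h_\mu(\xi)=h^\lam_\mu(\xi)=h(\cM_\mu(\xi)).
$$
By Lemma \ref{L:att}(1), $\cM_\mu(\xi)$ is defined by the equations $A_i=z^{v_i}$ and the vanishing of those $M_a^\pm$ that have positive degree.

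For $\ell\ge0$ let $\mathfrak A_\ell$ be the locally finite arrangement of hyperplanes $(\xi,a)\in\ZZ$, where $a>0$ and $\hgt a\le\ell$. It does not depend on $\lam$ or $\mu$. If $n\le\ell$, then $\cM_\mu(\xi)$ is constant on its chambers. We call $\xi$ \emph{small} if it lies in the chamber where $0<(\xi,a)<1$ for all these $a$. We call $\xi$ \emph{generic} if $(\xi,a)\notin\QQ$ for all non-zero $a\in Q$. Finally, set
$$
\mathcal C^\lam_\mu=\cM_\mu(\xi)\ \text{ for small }\xi,\qquad
\cM^\pm=\cM^{\lam,\pm}_\mu=\{M_a^\mp=0\text{ for all }a\}.
$$
The sets $\cM^\pm$ are the two attracting sets of the diagonal subgroup $\CC^*\subset(\CC^*)^I$.

\section{Dimension estimates}\label{S:dim}

\begin{Prop}\label{P:sympl}
The variety $\cM$ is symplectic. The diagonal $\CC^*\subset(\CC^*)^I$ preserves the form and has finitely many fixed points.
\end{Prop}
\begin{proof}
Consider the closed $\mathfrak S$-invariant form
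$$
\omega=\sum_i\sum_{r\in R_i}d_i\,\frac{dy_r}{y_r}\wedge dx_r-\sum_{i<j}d_im_{ij}\sum_{r\in R_i,\ s\in R_j}\frac{dx_r\wedge dx_s}{x_r-x_s}.
$$
It is regular in the charts of \ref{SS:coord}; in case (b) the poles of the two sums cancel because $d_im_{ij}=d_jm_{ji}$. So it descends to $\cU$. Its top power is a non-zero multiple of $\Omega=\bigwedge_rd\log y_r\wedge dx_r$. This form has no zeros in cases (a) and (b). It has none in case (c) either, once we pass to the coefficients of $A_i$ and $B_i^+$, since the two Vandermonde Jacobians cancel. Thus $\omega$ is symplectic on $\cU$, and hence on the smooth locus of $\cM$. It is invariant under $(\CC^*)^I$.

To see that the singularities are canonical, suppose that $\Omega$ has a pole along a divisor on a resolution of $\cM$. Extend the corresponding valuation to $\CC(x,y)$. By the ramification formula $\Omega$ still has a pole. The valuation has a center on $\bA^R\times(\mathbb P^1)^R$. There $\Omega$ has only logarithmic poles, along the normal crossing divisor $\{y_r=0,\infty\}$. So the center is a stratum of that divisor, and it dominates $\bA^R$. But over a dense open subset of $\bA^v$ the variety $\cU$ is affine, so it coincides with $\cM$, and $\Omega$ is a regular form on a smooth variety. This is a contradiction.

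All $M_a^\pm$ vanish on the fixed locus of $\CC^*$, so that locus is finite over $\bA^v$. Its intersection with a leaf is a symplectic submanifold. The coefficients of the $A_i$ are $\CC^*$-invariant and Poisson commute, so their restrictions to this submanifold commute too. Commuting functions can define a quasi-finite map on a symplectic manifold only in dimension zero.
\end{proof}

The fixed points of $\CC^*$ are isolated, so they are fixed by $\TT$. Hence $A_i=z^{v_i}$ at these points, and therefore on $\cM^\pm$. By Lemma \ref{L:semismall} and \eqref{E:braden}, $H^*_c(\cM^+,\IC)$ is concentrated in degree $0$. Denote its dimension by $f^\lam_\mu$, and put
$$
f^\lam=\sum_\mu f^\lam_\mu\,e^\mu .
$$
Note that $f^\lam_\lam=1$. Every $\cM_\mu(\xi)$ is $\TT$-stable and contains all $\TT$-fixed points. So for every $\xi$,
\begin{equation}\label{E:euler}
h^\lam_\mu(\xi)\big|_{t^{1/2}=-1}=f^\lam_\mu .
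\end{equation}

\begin{Cor}\label{C:est}
Let $\xi$ be generic.
\begin{enumerate}
\item We have $h_\mu(\xi)=\sum_k\dim H^k_c(\cM_\mu(\xi),\IC)\,t^{-k/2}$.
\item If all $\xi_i$ and $\zeta_i$ exceed a bound depending only on $n$, then $h^\lam_\mu(\xi)=f^\lam_\mu$.
\item If $\mu<\lam$ is dominant and $\xi$ is small, then $h_\mu(\xi)\in t^{1/2}\ZZ_{\ge0}[t^{1/2}]$.
\item If $\mu\ne0$, then $h^0_\mu(\xi)=0$. In particular $f^0=1$.
\end{enumerate}
\end{Cor}
\begin{proof}
For (1), apply \eqref{E:pure} to an integral cocharacter of $\TT$ whose direction is close to $((\xi_i),1)$. In case (2) we have $\cM_\mu(\xi)=\cM^+$ by \eqref{E:deg}. In case (4) the set $\cM_\mu(\xi)$ is empty by \eqref{E:unit}.

For (3) we show by induction that $\psi(a)=\frac12(a,a)+(\mu,a)$ is non-negative for $0\le a\le v$. If $(a,\al_i)\le0$ for all $i$, then $\psi(a)=(\lam,a)-(v-\frac12a,a)\ge0$. Otherwise $(a,\al_i)\ge d_i$ for some $i$. Then $a_i>0$, and
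$$
\psi(a)-\psi(a-\al_i)=(a,\al_i)-d_i+d_i\mu_i\ge0 .
$$
Thus every $M_a^-$ has positive degree, and $\cM_\mu(\xi)\subset\cM^+$. All coefficients of the $B_i^\pm$ have positive degree as well. So $\dim\cM_\mu(\xi)<n$ by Proposition \ref{P:finite}(2), and Lemma \ref{L:semismall} gives $H^k_c(\cM_\mu(\xi),\IC)=0$ for $k\ge0$.
\end{proof}

\section{Changing one vertex}\label{S:vertex}

\subsection{Matrices}
In this section we fix $i\in I$ and the degrees $v_j$ for $j\ne i$. Write $p=p_i$ and $N=\deg p$. For $u\ge0$ let $\cG_u$ be the scheme of collections consisting of polynomials $(A_j)_{j\ne i}$ and a polynomial matrix
$$
g=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad\det g=p,\quad A\text{ monic of degree }u,\quad\deg B,\deg C<u .
$$
The entry $D$ is determined by the rest. Taking $(A,B,C)=(A_i,B_i^+,B_i^-)$ defines a map $\cM_\mu\to\cG_{v_i}$.

The solutions of $BC=-p$ in $\CC[z]/(z-x)^m$ form a set of dimension $m$. Indeed, if $B$ has order $j$ at $x$, then $B$ depends on $m-j$ parameters and $C$ on at most $j$. Hence the fibers of $\cG_u$ over the space of all $(A,(A_j))$ have dimension $u$. Since $\cG_u$ is cut out by $u$ equations, it has pure dimension $2u+\sum_{j\ne i}v_j$. The same count shows that the fibers of $\cU\to\cG_{v_i}$ have dimension at most $\sum_{j\ne i}v_j$.

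Let $0\le k\le v_i$, and put $u=v_i-k$ and $\mu'=\mu+k\al_i$.

\begin{Lem}\label{L:transfer}
Let $\cE$ be an affine scheme with smooth maps to $\cG_{v_i}$ and $\cG_u$, given by the same $(A_j)_{j\ne i}$ and by matrices $g$ and $g'$. Suppose that $g'=g_1gg_2$ with $g_1,g_2\in SL_2(\CC[\cE][z,U^{-1}])$, where $U$ is a polynomial that is coprime to each $A_j$ at every point of $\cE$. Then the formulas
\begin{equation}\label{E:transfer}
B_j'^+\equiv B_j^+\Bigl(\frac{(gg_2)_{11}}{A}\Bigr)^{m_{ji}},\quad
B_j'^-\equiv B_j^-\Bigl(\frac{(g_1g)_{11}}{A}\Bigr)^{m_{ji}}\pmod{A_j},\qquad j\ne i,
\end{equation}
extend to an isomorphism $\cE\times_{\cG_{v_i}}\cM_\mu\simeq\cE\times_{\cG_u}\cM_{\mu'}$ over $\cE$.
\end{Lem}
\begin{proof}
Denote the entries of $g'$ by $A',B',C',D'$. We have $(gg_2)_{11}(g_1g)_{11}\equiv AA'$ modulo $\det g$, hence modulo $A_j$ for $j\sim i$. So, where $AA'$ is coprime to these $A_j$, the formulas \eqref{E:transfer} preserve \eqref{E:eq}. They are inverse to the analogous formulas for $g=g_1^{-1}g'g_2^{-1}$. Both fiber products are normal and affine. By symmetry it is therefore enough to show that the map is defined at every point $y$ of codimension $\le1$ of the source.

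Such a point lies over $\cU$. By the dimension counts above, its image in $\cE$ has codimension $\le1$. The same then holds for its images in $\cG_{v_i}$, in $\cG_u$, and in the spaces of $(A,(A_j))$ and of $(A',(A_j))$.

The polynomials $A',B',C'$ have no common root at $y$. Indeed, such a root $x$ is a root of $p$, which is a condition of codimension $1$ on $(A',(A_j))$. Over a general point satisfying it, the only equation at $x$ is $B'(x)C'(x)=0$. So $B'(x)=C'(x)=0$ has codimension $2$ in $\cG_u$.

We now work over the strict henselization at $y$, where the roots of our polynomials separate into clusters. We check regularity and the sign condition for each cluster $x$.

\emph{Case 1: $A_j(x)\ne0$ for all $j\sim i$.} The data at $x$ with $j\ne i$ are unchanged. If $A'(x)=0$, then $B'(x)$ or $C'(x)$ is non-zero, and this gives a sign for $i$.

\emph{Case 2: $A_j(x)=0$ for some $j\sim i$, and $A(x)A'(x)\ne0$.} The multipliers in \eqref{E:transfer} are units at $x$, and the old signs still work.

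\emph{Case 3: $A_j(x)=0$ for some $j\sim i$, and $A(x)A'(x)=0$.} This is already a condition of codimension $1$. So $x$ is a simple non-zero root of $A_j$, and $A_l(x)\ne0$ for $l\ne i,j$. Lift it to a root $x_s$ of $A_j$ in the local ring, and put $m=m_{ji}$. The matrix $g(x_s)$ has determinant zero and is non-zero at $y$. Thus $g(x_s)=\varphi\psi$, where the column $\varphi$ and the row $\psi$ are non-zero at $y$. Then $g'(x_s)=\varphi'\psi'$ with $\varphi'=g_1(x_s)\varphi$ and $\psi'=\psi g_2(x_s)$. Formula \eqref{E:transfer} says that
$$
y_s'^+/\psi_1'^{\,m}=y_s^+/\psi_1^m,\qquad y_s'^-/\varphi_1'^{\,m}=y_s^-/\varphi_1^m .
$$
By \eqref{E:eq} the product of these two ratios is a unit. We claim that each of them is a unit. This is clear if $A(x)\ne0$. Otherwise the sign condition says that either $B(x)\ne0$ and $y_s^-$ is a unit, or $C(x)\ne0$ and $y_s^+$ is a unit. In the first case $\varphi_1$ is a unit, and in the second $\psi_1$ is, so the claim follows.

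Hence $y_s'^+$ and $y_s'^-$ are unit multiples of $\psi_1'^{\,m}$ and $\varphi_1'^{\,m}$, and in particular they are regular. If $A'(x)\ne0$, both are units. If $A'(x)=0$, exactly one of $\varphi_1',\psi_1'$ vanishes at $y$. If it is $\psi_1'$, then $B'(x)\ne0$ and $y_s'^-$ is a unit. If it is $\varphi_1'$, then $C'(x)\ne0$ and $y_s'^+$ is a unit. This is the sign condition.
\end{proof}

For a real number $x$ put $\varepsilon(x)=1$ if $x<0$, and $\varepsilon(x)=0$ otherwise.

\begin{Prop}\label{P:rankone}
\begin{enumerate}
\item If $\xi_i\notin\ZZ$, then for every $\mu$
$$
h_\mu(\xi)=t^{\varepsilon(\zeta_i)-\varepsilon(\xi_i)}\,h_{s_i\mu}(s_i\xi).
$$
\item Suppose that $\xi_i=k$ is an integer with $1\le k\le v_i$, and that $\zeta_i\ge0$. Let $b$ be the coefficient of $z^{v_i-k}$ in $B_i^+$. Then
$$
h\bigl(\cM_\mu(\xi)\cap\{b\ne0\}\bigr)=(1-t)\,h_{\mu+k\al_i}(s_i\xi).
$$
\end{enumerate}
\end{Prop}
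\begin{proof}
Statement (1) is unchanged when $s_i$ is applied to $(\mu,\xi)$. So we may assume that $k:=-\mu_i\ge0$, and then $\mu'=s_i\mu$. We may also assume that $\mu\le\lam$, since otherwise both sides vanish. Suppose that $k>v_i$, that is, $N<v_i$. Then $\cM_{\mu'}$ is empty. On $\cM_\mu(\xi)$ we have $A=z^{v_i}$ and $p=z^N$, and all exponents in $BC$ exceed $(v_i-\xi_i)+(v_i+\zeta_i)=N$. This contradicts \eqref{E:eq}, so $\cM_\mu(\xi)$ is empty too.

Thus in both cases we may assume that $u=v_i-k\ge0$. We have $N=v_i+u$ in case (1), and $N=v_i+u+\zeta_i$ in case (2). We grade $\cM_\mu$ and $\cG_{v_i}$ by $\xi$, and $\cM_{\mu'}$ and $\cG_u$ by $s_i\xi$.

\emph{Step 1: the correspondence.} Let $\sigma=\mat0{-1}10$. Define a matrix $\bar g$, and a fixed point $o\in\cG_{v_i}$ with $A_j=z^{v_j}$, as follows:
\begin{align*}
\text{in case (1),}\quad&\bar g=\sigma^{-1}g\sigma=\mat D{-C}{-B}A,&&o=\mat{z^{v_i}}00{z^u};\\
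\text{in case (2),}\quad&\bar g=g\sigma=\mat B{-A}D{-C},&&o=\mat{z^{v_i}}{z^u}0{z^{N-v_i}}.
\end{align*}
Let $\cE\to\cG_{v_i}$ parametrize the factorizations $\bar g_{11}=A'U$, where $A'$ is monic of degree $u$ and $U$ is coprime to $A'\prod_{j\ne i}A_j$. This map is \'etale. The scheme $\cE$ is graded, with $A'$ of degree $u$ and $U$ of degree $0$. The point $o$ lifts to it, with $U=1$.

The matrix $\bar g\cdot\operatorname{diag}(U^{-1},U)$ has upper left entry $A'$. By one row operation and one column operation we replace its off-diagonal entries by their remainders modulo $A'$. The resulting matrix $g'=g_1gg_2$ defines a graded map $\phi:\cE\to\cG_u$. It sends $o$ to $o'=\operatorname{diag}(z^u,z^{N-u})$.

\emph{Step 2: $\phi$ is smooth at $o$.} Near $o$, the map $\phi$ is a base change of the analogous map in which $p$ is an arbitrary monic polynomial of degree $N$. Source and target are then smooth, since the only condition on $p$ is $p\equiv-BC$ modulo $A$. The tangent space of the target at $o'$ consists of all $(\dot A',\dot B',\dot C',\dot p)$, where the first three have degree $<u$, and $\dot p$ has degree $<N$ and is divisible by $z^u$. The tangent space of the source consists of all $\dot A,\dot B,\dot C$ of degree $<v_i$ and $\dot D$ of degree $<N-v_i$. With congruences taken modulo $z^u$, the differential in case (1) is
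$$
\dot A'=\dot D,\qquad\dot B'\equiv-\dot C,\qquad\dot C'\equiv-\dot B,\qquad\dot p=z^u\dot A+z^{v_i}\dot D ,
$$
which is surjective. In case (2) it is
$$
\dot A'\equiv\dot B,\quad\dot B'\equiv z^k\dot A'-\dot A,\quad\dot C'\equiv\dot D-z^{\zeta_i}\dot A',\quad\dot p=z^{N-v_i}\dot A+z^{v_i}\dot D-z^u\dot C .
$$
Here $\dot B,\dot A,\dot D$ modulo $z^u$ give arbitrary $\dot A',\dot B',\dot C'$. Then $\dot C$ and the higher terms of $\dot D$ give an arbitrary $\dot p$. So in both cases $\phi$ is smooth at $o$, of relative dimension $2k$.

Let $\kappa$ be the number of negative degrees in the relative cotangent space. In case (1) these degrees are $l-\xi_i$ and $l+\zeta_i$ for $1\le l\le k$. They form $k$ pairs $\{l-\xi_i,\ 1-(l-\xi_i)\}$. Each pair contains exactly one negative number, unless $l-1<\xi_i<l$. Hence $k-\kappa$ is $1$ if $\zeta_i<0<\xi_i$ and $0$ otherwise; that is, $k-\kappa=\varepsilon(\zeta_i)-\varepsilon(\xi_i)$. In case (2) all degrees on the target are positive, and the negative degrees on the source are $l-k$ for $1\le l<k$. Hence $k-\kappa=1$.

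\emph{Step 3: comparison.} After inverting a function of degree $0$ on $\cE$, we may assume that $\phi$ is smooth everywhere. Lemma \ref{L:transfer} then applies. We have $(gg_2)_{11}=B/U$, while $(g_1g)_{11}$ is $C$ in case (1) and $A$ in case (2). The ratios $B/(UA)$ and $C/A$ have degrees $-\xi_i$ and $\zeta_i$. On the other hand $(s_i\xi)_j=\xi_j+m_{ji}\xi_i$, and $s_i\xi+\mu'$ equals $s_i\zeta$ in case (1) and $\zeta$ in case (2). So the isomorphism \eqref{E:transfer} is graded. It therefore restricts to
$$
\cE_o\times_{\cG_{v_i}}\cM_\mu(\xi)\simeq\cE_o\times_{\cG_u}\cM_{\mu'}(s_i\xi).
$$
By Lemma \ref{L:att}(2), the left side is the part $Z$ of $\cM_\mu(\xi)$ lying over $(\cG_{v_i})_o$. No coordinate on $\cG_u$ has degree $0$, so all of $\cM_{\mu'}(s_i\xi)$ lies over $(\cG_u)_{o'}$, and the right side is $\bA^\kappa\times\cM_{\mu'}(s_i\xi)$. Intersection complexes are compatible with smooth pull-back, so the two pull-backs differ by $[2k](k)$. Hence
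$$
h(Z)=t^{k-\kappa}\,h_{\mu'}(s_i\xi).
$$
In case (1) we have $Z=\cM_\mu(\xi)$. In case (2) we have $Z=\cM_\mu(\xi)\cap\{b=1\}$. The $i$-th factor of $\TT$ identifies $\cM_\mu(\xi)\cap\{b\ne0\}$ with $\CC^*\times Z$, which multiplies $h(Z)$ by $t^{-1}-1$.
\end{proof}

\section{Wall-crossing and proof of Theorem \ref{T:main}}\label{S:wall}

\subsection{The Weyl group}
For $w\in W$ let $n_w(\xi)$ be the number of positive real roots $\beta$ with $w\beta<0$ and $\langle\xi,\beta^\vee\rangle<0$. Applying Proposition \ref{P:rankone}(1) along a reduced expression, we get for generic $\xi$
\begin{equation}\label{E:weyl}
h_\mu(\xi)=t^{n_w(\zeta)-n_w(\xi)}\,h_{w\mu}(w\xi).
\end{equation}
Together with \eqref{E:euler}, this shows that $f^\lam$ is $W$-invariant.

We call $\xi$ \emph{subgeneric} if $Q_\xi=\{a\in Q:(\xi,a)\in\QQ\}$ has rank one. In that case $\xi^+$ and $\xi^-$ denote generic points sufficiently close to $\xi$, on the two sides of the hyperplane through $\xi$ orthogonal to $Q_\xi$. If $Q_\xi$ contains a positive real root $\beta$, we choose the sides so that $\langle\xi^+-\xi,\beta^\vee\rangle>0$.

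\begin{Prop}\label{P:wall}
Let $\xi$ be a subgeneric point of the Tits cone.
\begin{enumerate}
\item If $Q_\xi$ contains no real root, then $h_\mu(\xi^+)=h_\mu(\xi^-)$.
\item Let $\beta\in Q_\xi$ be a positive real root with $\langle\zeta,\beta^\vee\rangle>-1$, and put $k=\langle\xi,\beta^\vee\rangle$. If $k$ is not a positive integer, then $h_\mu(\xi^+)=h_\mu(\xi^-)$. If it is, then
$$
h_\mu(\xi^+)-h_\mu(\xi^-)=(1-t)\,t^{m}\,h_{\mu+k\beta}(s_\beta\xi^+),
$$
where the integer $m$ does not depend on $\lam$ or $\mu$.
\end{enumerate}
\end{Prop}
\begin{proof}
The sets $\cM_\mu(\xi^\pm)$ coincide unless some $M_a^+$ or $M_a^-$ has degree $0$ at $\xi$. Such an $a$ lies in $Q_\xi$ and satisfies $0<a\le v$.

(1) The power of $t$ in \eqref{E:weyl} is the same at $\xi^+$ and $\xi^-$. So we may replace $(\mu,\xi)$ by $(w\mu,w\xi)$. If some $wQ_\xi$ meets $Q_+$ only in $0$, we are done. Otherwise each $wQ_\xi$ has a generator in $Q_+$. None of these generators is a simple root, so the simple reflections permute them. Choose $w$ for which this generator has minimal height.

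After this replacement, every positive $a\in Q_\xi$ satisfies $(a,\al_i)\le0$ for all $i$, and $Wa\subset Q_+$. The point $\xi$ is conjugate to a regular dominant point, so $(\xi,a)>0$. For $a\le v$, formula \eqref{E:deg} now gives
$$
\deg M_a^+<0,\qquad\deg M_a^-=(\xi+\lam,a)-(v-\tfrac12a,\,a)>0 .
$$

(2) Suppose first that $\beta=\al_i$. The degrees of $M^+_{l\al_i}$ and $M^-_{l\al_i}$ are $d_il(l-k)$ and $d_il(l+\zeta_i)>0$. So only $M^+_{k\al_i}$ can have degree $0$, and this requires $k$ to be an integer with $1\le k\le v_i$. For integers $k>v_i$ the variety $\cM_{\mu+k\al_i}$ is empty, and the formula holds trivially.

Let $1\le k\le v_i$. Then $\cM_\mu(\xi^+)=\cM_\mu(\xi)$, and $\cM_\mu(\xi^-)$ is the zero set of $M^+_{k\al_i}$ in $\cM_\mu(\xi)$. This zero set is given by $b=0$. Indeed, $b$ has positive degree at $\xi^-$. Conversely, where $b=0$ only coefficients of $B_i^+$ of negative degree survive, so $M^+_{k\al_i}$ vanishes. Proposition \ref{P:rankone}(2) now gives the jump $(1-t)h_{\mu+k\al_i}(s_i\xi)$. The function $h_{\mu+k\al_i}$ is constant near $s_i\xi$, because $(s_i\xi)_i=-k<0$ and $\zeta$ is unchanged. This proves (2) with $m=0$.

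In general choose $w$ with $w\beta=\al_i$ and apply \eqref{E:weyl} to each term. The function $n_w$ is constant near $\xi$, near $s_\beta\xi$ and near $\zeta$, since $w\beta>0$. We have $s_\beta\xi+\mu+k\beta=\zeta$, so the factors $t^{n_w(\zeta)}$ cancel. We obtain the formula with $m=n_w(s_\beta\xi)-n_w(\xi)$.
\end{proof}

Let $\Omega$ be the set of $\zeta\in\Lambda_\RR$ such that $\langle\zeta,\beta^\vee\rangle>-1$ for all positive real roots $\beta$. It is stable under adding dominant elements.

\begin{Lem}\label{L:kernel}
Let $\ell\ge0$, and let $\xi$ be a generic point of the Tits cone. There is a finite sum $\Theta_\xi=1+\sum_{a>0}\theta_ae^{-a}$, with $\theta_a\in\ZZ[t^{\pm1}]$, such that
$$
h^\lam_\mu(\xi)=[f^\lam\,\Theta_\xi]_\mu
$$
for all dominant $\lam$ and all $\mu\le\lam$ with $\hgt(\lam-\mu)\le\ell$ and $\xi+\mu\in\Omega$.
\end{Lem}
\begin{proof}
We use induction on $\ell$; for $\ell=0$ take $\Theta_\xi=1$. Choose a regular dominant $\eta$ such that every point of the ray $\xi+\RR_{\ge0}\eta$ is generic or subgeneric. Along this ray $\xi$ stays in the Tits cone and $\xi+\mu$ stays in $\Omega$. By Corollary \ref{C:est}(2), there is a generic point of the ray, independent of $\lam$ and $\mu$, at which $h^\lam_\mu=f^\lam_\mu$. Before reaching it the ray crosses $\mathfrak A_\ell$ finitely many times.

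By Proposition \ref{P:wall}, $f^\lam_\mu-h^\lam_\mu(\xi)$ is therefore a finite sum of terms $(1-t)t^m\,h^\lam_{\mu+k\beta}(\xi')$. Here $k\beta>0$, and $\xi'$ is a generic point of the Tits cone close to the reflected crossing point. The data $m$, $k\beta$, $\xi'$ can be chosen independently of $\lam$ and $\mu$, because all our functions are constant on the chambers of $\mathfrak A_\ell$. The element $\xi'+k\beta-\xi$ is close to a positive multiple of $\eta$, so it is dominant. Hence $\xi'+\mu+k\beta\in\Omega$.

By induction, $h^\lam_{\mu+k\beta}(\xi')=[f^\lam e^{-k\beta}\Theta_{\xi'}]_\mu$; both sides vanish if $\mu+k\beta\not\le\lam$. So we may take $\Theta_\xi=1-\sum(1-t)t^me^{-k\beta}\Theta_{\xi'}$.
\end{proof}

\begin{Lem}\label{L:equal}
If $\xi$ is generic and small for $\mathfrak A_\ell$, then $\Theta_\xi$ and $\Theta$ agree in all heights $\le\ell$.
\end{Lem}
\begin{proof}
Suppose that their coefficients at $e^{-a}$ differ, with $0<\hgt a\le\ell$ minimal.

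If $-a$ is dominant, take $\lam=0$ and $\mu=-a$. Corollary \ref{C:est}(4) gives $[\Theta_\xi]_{-a}=0$, and Lemma \ref{L:theta}(1) gives $[\Theta]_{-a}=0$. This is a contradiction.

Otherwise $\langle a,\al_i^\vee\rangle\ge1$ for some $i$. Choose a dominant $\lam$ with $\lam_i=\langle a,\al_i^\vee\rangle-1$ and with the other $\lam_j$ large, and put $\mu=\lam-a$. Then $\mu_i=-1$, and $s_i\mu=\mu+\al_i\le\lam$ is dominant. Since $s_i$ permutes the positive real roots other than $\al_i$, both $\xi+\mu$ and $\xi+s_i\mu$ lie in $\Omega$.

Take a subgeneric point on the facet $\xi_i=0$ of the small chamber. Let $\xi^+$ be a nearby generic small point, and let $\xi^-=s_i\xi^+$. Proposition \ref{P:rankone}(1) and Proposition \ref{P:wall}(2) with $k=0$ give
$$
h_\mu(\xi)=h_\mu(\xi^+)=t\,h_{s_i\mu}(\xi^-)=t\,h_{s_i\mu}(\xi^+)=t\,h_{s_i\mu}(\xi).
$$
Thus $[f^\lam\Theta_\xi]_\mu=t[f^\lam\Theta_\xi]_{\mu+\al_i}$. By Lemma \ref{L:theta}(2) the same equation holds for $\Theta$. Subtract the two equations. Since $f^\lam_\lam=1$ and $\hgt a$ is minimal, we get $[\Theta_\xi-\Theta]_{-a}=0$, again a contradiction.
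\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
By Lemmas \ref{L:kernel} and \ref{L:equal}, $h(\mathcal C^\lam_\mu)=[f^\lam\Theta]_\mu$ for all dominant $\mu\le\lam$. Since $f^\lam$ is $W$-invariant, Lemma \ref{L:theta}(1) gives
$$
f^\lam=P_\lam+\sum_{\mu<\lam}h(\mathcal C^\lam_\mu)\,P_\mu ,
$$
where the sum is over dominant $\mu$. The left side does not depend on $t$. By Corollary \ref{C:est}(3), each $h(\mathcal C^\lam_\mu)$ in the sum vanishes at $t=0$. Hence
$$
f^\lam=P_\lam|_{t=0}=\chi_\lam .
$$
Together with Lemma \ref{L:semismall}, this proves (3).

It follows that $h(\mathcal C^\lam_\mu)=[\chi_\lam\Theta]_\mu=c_{\lam\mu}$, which is a polynomial in $t$. Corollary \ref{C:est}(1) now gives (2), and in particular the coefficients of $c_{\lam\mu}$ are non-negative. Its degree is at most $n$ because $\IC$ lies in degrees $\ge-2n$. By \eqref{E:euler}, its value at $t=1$ is $f^\lam_\mu=\dim L(\lam)_\mu$. Finally, \eqref{E:LK} follows from $\chi_\lam=\sum c_{\lam\mu}P_\mu$ and \eqref{E:mac}. This proves (1).\qed

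\end{document}
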